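\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
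\numberwithin{equation}{section}

\begin{document}

\title[Delocalization for monotone potentials]{Absolutely continuous spectrum for multi-dimensional quasiperiodic operators with monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that localization at all couplings fails for quasiperiodic operators on $\Z^d$, $d\ge2$, with Lipschitz monotone sampling functions and Diophantine frequencies. For every $r$, there are Diophantine frequency vectors and arbitrarily $C^r$-small perturbations of the Maryland potential for which the operator has a metal--insulator transition: it is localized at small hopping and has absolutely continuous spectrum at larger values of the hopping.
\end{abstract}
\maketitle

\section{Introduction}
The starting point of this paper is the work \cite{KKPS} on the operators
\begin{equation}\label{eq_H}
(H(x)\psi)_n=\ep\sum_{|n'-n|_1=1}\psi_{n'}+f(x+\omega\cdot n)\psi_n,\qquad \psi\in\ell^2(\Z^d).
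\end{equation}
The function $f$ is of {\it Maryland type}: it is $1$-periodic, and on $(-1/2,1/2)$ it is continuous, non-decreasing, and runs from $-\infty$ to $+\infty$. It is called {\it Lipschitz monotone} if $f(y)-f(x)\ge y-x$ for $x<y$ in this interval. The vector $\omega$ is {\it Diophantine with exponent $\tau$} if, for some $c>0$,
$$
\|n\cdot\omega\|:=\dist(n\cdot\omega,\Z)\ge c|n|^{-\tau},\qquad n\in\Z^d\setminus\{0\}.
$$

For Diophantine $\omega$, Anderson localization holds at {\it every} $\ep$ for the Maryland model $f(x)=\tan\pi x$ in any dimension \cite{GFP,FP,Simon}. For $d=1$, the same is true for wide classes of bounded and unbounded Lipschitz monotone functions \cite{JK1,K,JK2}, and even for many functions with flat pieces \cite{JLS}. For $d\ge2$ and general $f$, the results in the literature are perturbative \cite{BLS,KPS1,KKPS,CSZ,KPS2}; see also the recent account in \cite{KPS3}. We will use the following one \cite[Theorem 1.1 and Corollary 1.2]{KPS2}: if $f$ is Lipschitz monotone, $\omega$ is Diophantine, and $0<\ep<\ep_0(d,\omega)$, then every $H(x)$ has an orthonormal basis of exponentially decaying eigenvectors.

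This raises the question whether the smallness of $\ep$ is a limitation of the methods, or whether monotone potentials can have a metallic phase. It is suggested in \cite{KKPS} that localization might break down if $f$ has a flat piece whose lattice sites form an unbounded cluster. We show that it can break down with no flat pieces at all, arbitrarily close to the Maryland model. Let
\begin{equation}\label{eq_g}
f(x)=\tan\pi x+g(x),\qquad g(x)=\sigma\sum_{j\ge1}j^{-r-2}(\gamma_{2j-1}\cos2\pi jx+\gamma_{2j}\sin2\pi jx),
\end{equation}
where $\gamma_i$ are independent and uniformly distributed on $[-1,1]$. Then $\|g\|_{C^r}=O(\sigma)$, and $f$ is Lipschitz monotone for small $\sigma$. Given a rectangle $\Pi=[\ep_1,\ep_2]\times[E_1,E_2]\subset(0,\infty)\times\R$, let $\PP$ be the product of the normalized Lebesgue measure on $\Pi$ and the distribution of $\gamma$.

\begin{thm}\label{th_main}
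Let $d\ge2$ and $r\ge r_0(d)$. There is $\tau=\tau(d,r)$ such that, for every $\Pi$, every $\eta>0$, and all sufficiently small $\sigma>0$, uncountably many Diophantine vectors $\omega$ with exponent $\tau$ have the following property. There is a Borel set $\cG$ of triples $(\ep,E,\gamma)$ with $\PP(\cG)>1-\eta$ such that, for every $(\ep,\gamma)$ and almost every $x$, the spectrum of the operator \eqref{eq_H}, \eqref{eq_g} on
$$
\cE=\{E\colon(\ep,E,\gamma)\in\cG\}
$$
is purely absolutely continuous and fills this set. That is, for Borel sets $B\subset\cE$, we have $\one_B(H(x))=0$ if and only if $|B|=0$.
\end{thm}

\begin{cor}\label{cor_main}
For all $d\ge2$, $r\in\N$, $\Pi$, and $\eta>0$, there are a Diophantine $\omega$ and a Lipschitz monotone $f=\tan\pi x+g$ with $\|g\|_{C^r}<\eta$ such that:
\begin{enumerate}
\item For all sufficiently small $\ep$, the operator $H(x)$ has Anderson localization.
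\item For all $\ep\in[\ep_1,\ep_2]$ outside a set of relative measure $\eta$, and almost every $x$, the absolutely continuous spectrum of $H(x)$ covers $[E_1,E_2]$ up to a set of relative measure $\eta$.
\end{enumerate}
\end{cor}

Thus the all-couplings theorems for $d=1$ do not extend to any higher dimension. Since $\ep_2$ can be arbitrarily small, the threshold $\ep_0(d,\omega)$ above cannot be made independent of $\omega$. For analytic non-monotone potentials, the failure of non-perturbative localization on $\Z^2$ was discovered by Bourgain \cite{Bourgain}.

We also mention what is not covered. Our frequencies form a set of measure zero, and $\tau$ is much larger than $r$. Some relation of this kind is unavoidable, see Remark \ref{rem_tau}. We make no claim about energies outside $\cE$, about bounded potentials such as $f(x)=\{x\}$, or about the flat piece scenario itself.

Our approach is as follows. At a fixed energy, we reduce the problem to a weighted shift $\varphi(\theta)\mapsto e^{2\pi\ii c(\theta)}\varphi(\theta+\omega)$ on $L^2(\T^d)$. For $g=0$, this is the classical solution of the Maryland model, and $c$ is analytic. For $g\ne0$, we show that $c$ typically has polynomially large Fourier coefficients along a sequence of resonant vectors $n_k$. The proof is inductive: once the resonances $n_{k-1}$ and $n_k$ are present, the Bloch functions spread so far that a small change of $g$ creates the resonance $n_{k+1}$. The Birkhoff sums of $c$ are then stretched, alternately, in two directions. This last mechanism is due to Yoccoz \cite{Yoccoz}, and was used to construct mixing flows \cite{Fayad} and flows with Lebesgue spectrum \cite{AFK}. In those works the cocycle is chosen freely. Here it is an implicit function of $d$ angles and the energy, and we only control a function of one variable.

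\section{Preliminaries: the dual equation and the frequency vector}
Let $\T=\R/\Z$, $e(t)=e^{2\pi\ii t}$, and $V(\theta)=2\ep\sum_{i=1}^d\cos2\pi\theta_i$. Birkhoff sums over the translation under consideration are denoted by $S_k$: thus $S_0F=0$ and $S_{k+1}F(\theta)=S_kF(\theta)+F(\theta+k\omega)$ for $k\in\Z$.

\subsection{Reduction to a weighted shift}
Fix $m\in\N$. For a real function $g=\sum_jg_je(jx)$, let $\|g\|_*=\sum_j(1+|j|)^{4m+2}|g_j|$. The function \eqref{eq_g} satisfies $\|g\|_*=O(\sigma)$ if $r\ge4m+2$. The Aubry dual of the eigenvalue equation, with the pole of the tangent removed, is
\begin{equation}\label{eq_dual}
(\cL w)_k:=\frac\ii2(w_k-w_{k-1})+W_ku_k+\sum_jg_ju_{k-j}=0,\qquad k\in\Z,
\end{equation}
where $u_k=(w_k+w_{k-1})/2$ and $W_k=V(\theta+k\omega)-E$. For two sequences $w,\tilde w$, define the current
$$
J_k(w,\tilde w)=w_k\overline{\tilde w_k}-2\ii\sum_{a\le k<b}\left(g_{a-b}u_b\overline{\tilde u_a}-g_{b-a}u_a\overline{\tilde u_b}\right).
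$$
The summand is antisymmetric in $a,b$, and therefore
\begin{equation}\label{eq_green}
\frac\ii2\left(J_k(w,\tilde w)-J_{k-1}(w,\tilde w)\right)=(\cL w)_k\overline{\tilde u_k}-u_k\overline{(\cL\tilde w)_k}.
\end{equation}

\begin{prop}\label{prop_cocycle}
Let $(\ep,E)\in\Pi$, $\omega\in\R^d$, and $\|g\|_*<\sigma_0(d,m,\Pi)$. Then the space of bounded solutions of \eqref{eq_dual} is spanned by one solution $w(\theta)$, which satisfies $J_k(w,w)=1$ and
\begin{equation}\label{eq_cov}
w_{k+l}(\theta)=e(S_kc(\theta))\,w_l(\theta+k\omega)
\end{equation}
with a real even function $c$ on $\T^d$. The functions $c$, $w_0$, and $v:=u_0$ are $C^{4m}$ in $(\theta,\ep,E,g)$ with bounds uniform in $\omega$, and are uniformly Lipschitz in $\omega$. The function $v$ does not vanish. For $g=0$,
\begin{equation}\label{eq_free}
c=\pi^{-1}\arctan(V-E),\qquad v=(1-\ii(V-E))^{-1}.
\end{equation}
\end{prop}
\begin{proof}
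Let $W$ be any real sequence from a fixed ball in $\ell^\infty(\Z)$. Normalize $w_{-1}>0$, and take as unknowns $a_k=|w_k|$ and $c_k=(2\pi)^{-1}\arg(w_k/w_{k-1})$. By \eqref{eq_green}, if all $u_k\ne0$, then $\cL w=0$ follows from the real system
$$
F_k(a,c):=\left(J_k(w,w)-1,\ \re(\overline{u_k}(\cL w)_k)\right)=0.
$$
The coefficient $g_j$ enters $F_k$ through $O(1+|j|)$ terms. Each of them is a product of two amplitudes and an exponential of a sum of at most $|j|+1$ phases, with all indices within distance $|j|+1$ from $k$. Hence $F$ is a $C^{4m}$ map on $\ell^\infty\times\ell^\infty$, with Lipschitz top derivatives, also jointly with $W$ and $g$. The part containing $g$ is $O(\|g\|_*)$, together with its derivatives in $(a,c)$.

For $g=0$, the first component is $a_k^2-1$. The second one is symmetric and homogeneous in $(a_k,a_{k-1})$, and equals $\cos^2(\pi c_k)(W_k-\tan\pi c_k)$ at $a\equiv1$. Thus $a_k=1$, $c_k=\pi^{-1}\arctan W_k$ is a solution, at which $DF=\mathrm{diag}(2,-\pi)$. The implicit function theorem gives, uniformly in $W$, a unique nearby solution for small $g$. It is $C^{4m}$ in $(W,g)$, commutes with shifts, and has $u_k\neq0$. This gives \eqref{eq_cov} with $c(\theta)=c_0$, as well as \eqref{eq_free}.

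At this solution, the matrix elements of $DF-\mathrm{diag}(2,-\pi)$ are bounded by $M_{k-l}$, where $\sum_j(1+|j|)M_j=O(\|g\|_*)$. By the Neumann series, $DF^{-1}$ is bounded in the norm $\sup_k|y_k|/(1+|k|)$. So the solution is Lipschitz in $W$ in this norm, in which $W$ is Lipschitz in $\omega$.

Let $\tilde w$ be another bounded solution. Then $J_k(\tilde w,w)$ is constant, and we can make it zero by subtracting a multiple of $w$. This gives $\|\tilde w\|_\infty=O(\|g\|_*)\|\tilde w\|_\infty$, so $\tilde w=0$. Finally, $k\mapsto\overline{w_{-k-1}(\theta)}$ solves \eqref{eq_dual} at $-\theta$, and uniqueness implies $c(-\theta)=c(\theta)$.
\end{proof}

Define a unitary operator $U=U_E$ on $L^2(\T^d)$ by $(U\varphi)(\theta)=e(c(\theta))\varphi(\theta+\omega)$. Then $u_k=U^kv$. A dot will denote the derivative in $g$ in the direction of a real trigonometric polynomial $\dot g$. The following is a version of the Hellmann--Feynman formula.

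\begin{lem}\label{lem_HF}
There is a continuous function $F$ on $\T^d$ such that
$$
\pi\dot c=\sum_j\dot g_j\,(U^{-j}v)\,\overline v+F(\cdot+\omega)-F.
$$
\end{lem}
\begin{proof}
The sequence $\dot w$ grows at most linearly, and $(\cL\dot w)_0=-\sum_j\dot g_ju_{-j}$. Differentiating \eqref{eq_cov} with $k=1$, we get $J_0(\dot w,w)(\theta)=2\pi\ii\dot c(\theta)+J_{-1}(\dot w,w)(\theta+\omega)$. Apply \eqref{eq_green} with $k=0$, and take $F=\frac\ii2J_{-1}(\dot w,w)$.
\end{proof}

\begin{prop}\label{prop_transfer}
Fix $\ep$ and $g$ as above, and let $\omega\notin\mathbb Q^d$. Suppose that $U_E$ has purely absolutely continuous spectrum for all $E$ in a Borel set $\cE\subset(E_1,E_2)$. Then, for almost every $x$, the maximal spectral type of $H(x)$ on $\cE$ is that of the Lebesgue measure.
\end{prop}
\begin{proof}
Let $\mu_x$ be the spectral measure of $H(x)$ at the site $0$. We claim that, for every $\omega$, $j\in\Z$, and $F\in C_c(E_1,E_2)$,
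\begin{equation}\label{eq_joint}
\int_\T e(jx)\int F\,d\mu_x\,dx=\frac1\pi\int F(E)\langle U_E^{-j}v,v\rangle\,dE.
\end{equation}
Both sides are continuous in $\omega$; for the left one, use strong resolvent convergence at almost every $x$. So assume that $\omega$ has finite order $q$ in $\T^d$.

A Bloch eigenvector has the form $\psi_n=e(n\cdot\theta)\phi(x+n\cdot\omega)$, where $\phi$ is a function on the $q$ points $x'\in x+q^{-1}\Z$ of $\T$. Put
$$
w_k=\sum_{x'}\frac{2\phi(x')}{1+e(x')}e(-kx'),\qquad\text{so that}\qquad u_k=\sum_{x'}\phi(x')e(-kx').
$$
Since $\tan\pi x=\ii(1-e(x))/(1+e(x))$, this is a bijection between Bloch eigenvectors and solutions of \eqref{eq_dual} with $w_{k+q}=e(-qx)w_k$. By Proposition \ref{prop_cocycle}, for fixed $\theta$ the eigenvalues are simple and lie on the curves $x=x_p(E):=(p-S_qc(\theta))/q$, $p\in\Z/q\Z$. We may take $u_k=U^kv(\theta)$. Lemma \ref{lem_HF} with $\dot g=-1$ gives $\pi x_p'(E)=q^{-1}\sum_{k=0}^{q-1}|u_k|^2=\|\phi\|^2$. Hence the contribution of $\theta$ to the left hand side of \eqref{eq_joint} is
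$$
\sum_p\int F(E)e(jx_p)\frac{|\phi(x_p)|^2}{\|\phi\|^2}x_p'(E)\,dE=\frac1{\pi q}\int F(E)\sum_{k=0}^{q-1}u_{k-j}\overline{u_k}\,dE.
$$
Integration in $\theta$ proves \eqref{eq_joint}.

Thus $d\mu_x(E)\,dx=\pi^{-1}d\nu_E(x)\,dE$, where $\nu_E\neq0$ is the spectral measure of $U_E^{-1}$ and $v$. On $\T\times\cE$ this measure has a density $\varrho(x,E)$, and $\int\varrho(x,E)\,dx>0$. For almost every $x$, the spectral measure at each site $n$ therefore equals $\varrho(x+n\cdot\omega,E)\,dE$ on $\cE$. By ergodicity, for almost every $(x,E)\in\T\times\cE$ one of these densities is positive.
\end{proof}

\begin{rem}\label{rem_tau}
Suppose that $\omega$ has exponent $\tau<4m-d$. Then $c$ is cohomologous to a constant, $\nu_E$ is pure point, and \eqref{eq_joint} excludes absolutely continuous spectrum in $(E_1,E_2)$ for almost every $x$. So $\tau$ in Theorem \ref{th_main} has to grow with $r$.
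\end{rem}

\subsection{The frequency vector}
We take $\omega=(\alpha,\beta)$, where $\beta\in\R^{d-2}$ is any fixed Diophantine vector with exponent $d$. For $d=2$, the vector $\beta$ and the index $\ell\in\Z^{d-2}$ below should be omitted. The vector $\alpha\in\R^2$ is built from large integers $\lambda_0,\lambda_1,\ldots$. Let
$$
n_{-2}=0,\quad n_{-1}=(1,0),\quad n_0=(0,1),\quad n_{k+1}=\lambda_kn_{k-1}-n_{k-2},
$$
and $q_k=(-1)^k\det(n_{k-1},n_k)$. Then $q_{-1}=0$, $q_0=1$, $q_1=\lambda_0$, and $q_{k+1}=\lambda_kq_k-q_{k-2}$. We require
\begin{equation}\label{eq_growth}
q_1\ge3,\qquad q_2\ge K_1^Q,\qquad (q_k/\sigma)^Q\le q_{k+1}\le(q_k/\sigma)^{2Q}\quad(k\ge2),
\end{equation}
where $K_1\ge q_1$ and $Q$ are large. Let $b_k,b_k'$ be the basis of $\R^2$ dual to $n_{k-1},n_k$, and let
$$
\alpha_0=0,\qquad\alpha_{k+1}=\alpha_k+b_k/q_{k+1},\qquad\alpha=\lim\alpha_k.
$$
By induction, $|n_k|\le q_k$. Therefore $|b_k|,|b_k'|\le1$ and $|\alpha-\alpha_k|\le2/q_{k+1}$. By \eqref{eq_growth}, different choices of $\lambda_2,\lambda_3,\ldots$ give different $\alpha$.

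The parameters are chosen in the following order: a large $m=m(d)$; $r\ge r_0:=4m+2$; a large $Q=Q(d,r)$; $\Pi$, $\beta$, and $q_1$; $\eta$, $K_1$, and $q_2$; $\sigma$; the remaining $q_k$. {\it The letter $C$ in an exponent denotes a number that depends only on $d$, and not on $m$, $r$, or $Q$.} Constants in $O(\cdot)$ and $\lesssim$ may depend on $d,r,\Pi,\beta,q_1$. They are absorbed by taking $K_1$ large.

\begin{lem}\label{lem_arith}
Let $\Gamma_k=\{n\in\Z^2\colon n\cdot\alpha_k\in\Z\}$. Then:
\begin{enumerate}
\item $\Gamma_k=\Z n_{k-1}+\Z n_k$, $\ n_{k-2}\cdot\alpha_k\equiv1/q_k\pmod1$, and $n_{k+1}\cdot b_k=q_{k+1}/q_k$.
\item If $n\in\Gamma_{k+1}\setminus\Z n_k$, then $|n|\ge q_{k+1}/q_k$.
\item If $\ell\ne0$, then $\|n\cdot\alpha_k+\ell\cdot\beta\|\gtrsim(|n|+|\ell|)^{-3(d+1)^2}$, uniformly in $k\ge1$.
\item $(\alpha,\beta)$ is Diophantine with exponent $\tau=8Q^2$.
\end{enumerate}
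\end{lem}
\begin{proof}
We have $n\cdot b_k=\det(n,n_k)/\det(n_{k-1},n_k)$, which gives the last claim of (1). Assume the other two for $k$. Then, modulo $1$,
$$
n_{k-1}\cdot\alpha_{k+1}\equiv1/q_{k+1},\qquad n_k\cdot\alpha_{k+1}\equiv0,\qquad n_{k+1}\cdot\alpha_{k+1}\equiv-1/q_k+1/q_k=0.
$$
Comparing indices, we get (1) for $k+1$. In (2), we have $|\det(n,n_k)|\ge q_{k+1}$.

To prove (3), let $N=|n|+|\ell|$. For each $k$,
$$
\|n\cdot\alpha_k+\ell\cdot\beta\|\ge q_k^{-1}\|q_k\ell\cdot\beta\|\gtrsim q_k^{-d-1}N^{-d}.
$$
Let $i\ge1$ be minimal with $N^{2d+2}\le q_{i+1}$. Then $q_i\lesssim N^{2d+2}$, which settles the case $k\le i$. For $k>i$, use the bound for $i$, compared to which $N|\alpha_k-\alpha_i|\le2N/q_{i+1}$ is small.

In (4), it remains to consider $\ell=0$, $n\ne0$. Let $k\ge2$ be minimal with $4|n|<q_{k+1}/q_k$, so that $q_k\le\max(q_2,|n|^2)$. By (2), $n\notin\Gamma_i$ for $i=k+1$ or $i=k+2$. Hence $\|n\cdot\alpha\|\ge1/q_i-2|n|/q_{i+1}\ge1/(2q_{k+2})$, and we apply \eqref{eq_growth}.
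\end{proof}

\subsection{Elimination of the extra variables}
Let $\omega$ be $(\alpha,\beta)$ or one of $(\alpha_k,\beta)$, $k\ge1$. Write the points of $\T^d$ as $(\theta,\theta'')\in\T^2\times\T^{d-2}$, and let $\bar c(\theta)$ be the average of $c$ over $\theta''$. By Lemma \ref{lem_arith}(3), the equation $h(\cdot+\omega)-h=c-\bar c$ has a solution with zero average over $\theta''$, uniformly bounded in $C^{3m}$. Conjugation by $e(h)$ transforms $U$ into
\begin{equation}\label{eq_sum}
\bigoplus_{\ell\in\Z^{d-2}}e(\ell\cdot\beta)\,\bar U,
\end{equation}
where $\bar U$ is the weighted shift on $L^2(\T^2)$ with weight $e(\bar c)$. Write $ve(h)=\sum_\ell A_\ell(\theta)e(\ell\cdot\theta'')$. Then $\|A_\ell\|_{C^m}\lesssim(1+|\ell|)^{-m}$.

Denote by $c_k$, $A_{k,\ell}$, $\bar U_k$ the objects $\bar c$, $A_\ell$, $\bar U$ for $\omega=(\alpha_k,\beta)$. Interpolating between the Lipschitz bound in $\omega$ and the $C^{4m}$ bound (in the angles, and along a line in the space of $g$), we see that $c$ and $v$ are $1/2$-H\"older in $\omega$ with values in $C^{2m}$. Together with Lemma \ref{lem_arith}(3), this gives
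\begin{equation}\label{eq_holder}
\|c_{k+1}-c_k\|_{C^m}+\|A_{k+1,0}-A_{k,0}\|_{C^m}+\|\dot g\|_*^{-1}\|\dot c_{k+1}-\dot c_k\|_{C^m}\lesssim q_{k+1}^{-1/2}.
\end{equation}

\section{Some properties of the periodic approximants}
The objects associated with $\alpha_k$ will be referred to as {\it stage $k$}. Let
$$
X_k(\theta)=S_{q_k}c_k(\theta)=q_k\sum_{n\in\Gamma_k}\hat c_k(n)e(n\cdot\theta),\qquad h_k(\theta)=\sum_{n\notin\Gamma_k}\frac{\hat c_k(n)e(n\cdot\theta)}{e(n\cdot\alpha_k)-1}.
$$
For $p\in\Z/q_k\Z$, let $\chi_{k,\ell}(\theta;p)$ be the part of the Fourier series of $A_{k,\ell}e(h_k)$ with frequencies satisfying $n\cdot\alpha_k\equiv-p/q_k$. These are the amplitudes of the Bloch functions. We abbreviate $\chi_k=\chi_{k,0}$. Clearly,
$$
\|X_k\|_{C^6}+\|h_k\|_{C^6}\lesssim q_k,\qquad\|\chi_{k,\ell}(\cdot\,;p)\|_{C^6}\lesssim q_k^C(1+|\ell|)^{-m}.
$$
With $x_p=(p-X_k(\theta))/q_k$, we have $\bar U_k^jA_{k,\ell}=e(-h_k)\sum_p\chi_{k,\ell}(\cdot\,;p)e(-jx_p)$. Integrate the identity of Lemma \ref{lem_HF} in $\theta''$ and sum it over the period. The result is
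\begin{equation}\label{eq_var}
\dot X_k(\theta)=\frac{q_k}\pi\sum_\ell\sum_p\dot g(x_p-\ell\cdot\beta)\,|\chi_{k,\ell}(\theta;p)|^2.
\end{equation}
The function $X_k$ is even for all $g$, and the points $x_p-\ell\cdot\beta$ are distinct. Hence each $|\chi_{k,\ell}(\cdot\,;p)|$ is even.

At stage $k$ we use the coordinates $\theta=tb_k+yb_k'$, that is,
$$
(t,y)=(n_{k-1}\cdot\theta,\ n_k\cdot\theta).
$$
Both $X_k$ and $|\chi_{k,\ell}|$ are $1$-periodic in $t$ and $y$. The second coordinate of stage $k$ is the first coordinate of stage $k+1$. Define two even functions on $\T$:
$$
\Phi_k(t)=X_k(t,0),\qquad\bar X_k(y)=\int_0^1X_k(t,y)\,dt.
$$
By Lemma \ref{lem_arith}(2) and the smoothness of $c_k$, the frequencies outside $\Z n_{k-1}$ contribute very little to $X_k$:
\begin{equation}\label{eq_flat}
\|X_k-\Phi_k\|_{C^6}\le q_k^{-m/2},\qquad k\ge2.
\end{equation}
The same argument, combined with \eqref{eq_holder}, gives
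\begin{equation}\label{eq_next}
\left\|q_kq_{k+1}^{-1}\dot\Phi_{k+1}-\dot{\bar X}_k\right\|_{C^2}\lesssim q_kq_{k+1}^{-1/2}\|\dot g\|_*.
\end{equation}

We will need the standard stationary phase formulas, see \cite[Chapter VIII]{Stein}. The polynomial dependence on $K$ comes from the usual proof: reduce the phase to $\pm s^2$ or $s^3$ near each stationary point, subtract the value of the amplitude there, and integrate by parts.

\begin{prop}\label{prop_sp}
Let $K\ge10$, $R\ge1$, $|I|\le1$, and let $\phi$ be real with $\|\phi'\|_{C^5(I)}\le K$.
\begin{enumerate}
\item If $|\phi'|+|\phi''|\ge1/K$ on $I$ and $|\phi'|\ge1/K$ at the endpoints, then
$$
\int_IAe(R\phi)=R^{-1/2}\sum_{\phi'(t)=0}\frac{A(t)\,e\left(R\phi(t)+\frac18\sgn\phi''(t)\right)}{|\phi''(t)|^{1/2}}+O\left(K^CR^{-1}\|A\|_{C^2}\right).
$$
\item If $\phi'(t_0)=\phi''(t_0)=0$, $|\phi'''(t_0)|\ge1/K$, and $I=[t_0-K^{-3},t_0+K^{-3}]$, then, with an absolute constant $c_*>0$,
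$$
\int_IAe(R\phi)=c_*R^{-1/3}\frac{A(t_0)e(R\phi(t_0))}{|\phi'''(t_0)|^{1/3}}+O\left(K^CR^{-2/3}\|A\|_{C^1}\right).
$$
\end{enumerate}
\end{prop}

To isolate one term in such sums, we use the probability weights $\mu_a=\mu_a(N)$ defined by
\begin{equation}\label{eq_weights}
\sum_{|a|\le N}\mu_ae(at)=\cos^{2N}\pi t\le\exp(-N\|t\|^2).
\end{equation}

\section{Creation of the next resonance}
The goal of this section is to find a variation of $g$ that adds an almost pure harmonic $\cos(2\pi n_{k+1}\cdot\theta)$ to $\bar X_{k+1}$.

\begin{defn}
Stage $k$ is {\it $K$-regular at $y$} if the following hold.
\begin{itemize}
\item[(reg1)] $|\Phi_k'|+|\Phi_k''|>1/K$ on $\T$, and $\|\Phi_k(t)-\Phi_k(0)\|>1/K$ at every critical point $t\ne0$ of $\Phi_k$.
\item[(reg2)] There are $t_1\in(0,1/2)$, $\iota=\pm1$, and $p_0\in\Z$ such that $\Phi_k(t_1)=\Phi_k(0)+\iota$ and
$$
|\chi_k(0,y;p_0)|>1/K,\qquad|\chi_k(t_1,y;p_0+\iota)|>1/K.
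$$
\end{itemize}
\end{defn}
We only use this in two cases: $k=1$, $y=0$, $K=K_1$; or $k\ge2$, $K=q_k^{5d}$. With these values of $K$, we simply say {\it regular}. Let $R=q_{k+1}/q_k$. A quantity is {\it negligible} if it is bounded by a power of $1/K$ that can be made arbitrarily large by the choice of $m$ and $Q$. Any fixed negative power of $R$ is negligible. In both cases above, so is $\|X_k(\cdot,y)-\Phi_k\|_{C^6}$.

\subsection{Bloch functions near a caustic}
\begin{lem}\label{lem_wkb}
There are functions $P(t,y)$ and $\tilde\chi(t,y;p)$ satisfying
$$
\|\partial_tP-(X_k-\bar X_k)\|_{C^6}+\|\tilde\chi-\chi_k\|_{C^6}\le K^CR^{-1/2}
$$
such that, in the coordinates $(y,s)$ of stage $k+1$, for $p'\in\Z$,
\begin{equation}\label{eq_wkb}
\begin{gathered}
|\chi_{k+1}(y,s;p')|=\Big|\sum_{p\in\Z}e(p(s-s_y))Z_p(y,p')\Big|,\\
Z_p(y,p')=\int_0^1\tilde\chi(t,y;p)\,e\big(RP(t,y)-(Rp-p')t\big)\,dt.
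\end{gathered}
\end{equation}
Here $s_y=(n_{k+1}\cdot b_k')y$, and the integrand is $1$-periodic in $t$.
\end{lem}
\begin{proof}
Write $h_{k+1}=RP+\tilde h$, where $RP$ is the part with frequencies in $\Gamma_k$. Let $\tilde\chi(\cdot\,;p)$ be the part of $A_{k+1,0}e(\tilde h)$ with $n\cdot\alpha_k\equiv-p/q_k$. All denominators are at least $1/q_{k+1}$, so the frequencies $|n|>R^{1/2}$ can be ignored by smoothness. Among the others, only multiples of $n_k$ lie in $\Gamma_{k+1}$. For $n\in\Gamma_k\setminus\Z n_k$,
$$
e(n\cdot\alpha_{k+1})-1=2\pi\ii\frac{n\cdot b_k}{q_{k+1}}\left(1+O(|n|/q_{k+1})\right).
$$
For $n\notin\Gamma_k$, the denominator $e(n\cdot\alpha_k)-1$ is at least $1/q_k$ in modulus and changes by $O(|n|/q_{k+1})$. In view of \eqref{eq_holder}, this gives the estimate for $\partial_tP$, the same estimate for $\tilde h-h_k$, and hence the one for $\tilde\chi$.

By Lemma \ref{lem_arith}(1), the frequencies of $\chi_{k+1}(\cdot\,;p')$ are $n=pn_{k+1}+ln_k-p'n_{k-1}$ with $p,l\in\Z$. For fixed $p$, these are exactly the vectors with $n\cdot\alpha_k\equiv-p/q_k$ and $n\cdot b_k=Rp-p'$. Their contribution at $\theta=tb_k+yb_k'$ is therefore $e((Rp-p')t)Z_p(y,p')$. Finally, $s=n_{k+1}\cdot\theta=Rt+s_y$.
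\end{proof}

We now choose $p'$ so that one of the integrals $Z_p$ has a cubic stationary point. This term dominates, and its interference with the others produces the required harmonic.

\begin{lem}\label{lem_caustic}
Suppose that stage $k$ is regular at $y$.
\begin{enumerate}
\item There are $\vartheta\in\R$ and real numbers $G_{p'}$, $p'\in\Z/q_{k+1}\Z$, with $|G_{p'}|\le R$, such that, in the $C^2$ norm in $s$,
$$
\sum_{p'}G_{p'}|\chi_{k+1}(y,s;p')|^2=\mathrm{const}+\cos(2\pi s+\vartheta)+O(R^{-1/7}).
$$
\item Let $y=0$ and $0<y_1\le R^{-1/3}$. For every $s$ and $\iota'=\pm1$, there is $p'$ with
$$
|\chi_{k+1}(0,s;p')|>1/R,\qquad|\chi_{k+1}(y_1,s;p'+\iota')|>1/R.
$$
\end{enumerate}
\end{lem}
\begin{proof}
Up to an additive constant, $\psi=\partial_tP(\cdot,y)$ is negligibly close to $\Phi_k$ in $C^6$. By (reg1), it has a critical point $t_0$ negligibly close to $0$, with $|\psi''(t_0)|\ge K^{-C}$. Let $\cT\subset\T$ be the set of $t\ne t_0$ for which $l_t:=\psi(t)-\psi(t_0)$ is an integer. Again by (reg1), $|\psi'|\ge K^{-C}$ on $\cT$, and $\cT\cup\{t_0\}$ is $K^{-C}$-separated. Since $\Phi_k$ is even, $\cT$ contains points $t_\pm$ negligibly close to $\pm t_1$, and $l_{t_\pm}=\iota$.

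Choose $p_*\in\Z$ and $\xi\in[0,1)$ with $Rp_0-p_*=R\psi(t_0)-\xi$. Let $N=\lfloor R^{1/20}\rfloor$ and $|a|\le N+1$. Then $Z_{p_0+l}(y,p_*+a)$ is an integral of the form $\int Ae(R\phi)$, with
$$
\phi'(t)=\psi(t)-\psi(t_0)-l,\qquad A(t)=\tilde\chi(t,y;p_0+l)\,e((a+\xi)t).
$$
For $|l|\ge K^C$, four integrations by parts bound it by $K^CN^4(R|l|)^{-4}$. For the other $l$, apply Proposition \ref{prop_sp} on a period whose endpoints are away from $\cT\cup\{t_0\}$. We obtain
\begin{equation}\label{eq_branches}
\begin{gathered}
|\chi_{k+1}(y,s;p_*+a)|=\Big|Z(a)+R^{-1/2}\sum_{t\in\cT}B_te(at+l_ts)+O(R^{-4/5})\Big|,\\
Z(a):=Z_{p_0}(y,p_*+a)=R^{-1/3}B_0e(at_0)+O(K^CR^{-1/2}).
\end{gathered}
\end{equation}
The first remainder is estimated in $C^2$ in $s$. The numbers $B_0,B_t$ do not depend on $a$ or $s$ and are bounded by $K^C$. By (reg2), $|B_0|,|B_{t_+}|\ge K^{-C}$. Hence
$$
|\chi_{k+1}(y,s;p_*+a)|^2=|Z(a)|^2+2R^{-5/6}\re\sum_{t\in\cT}\overline{B_0}B_t\,e(a(t-t_0)+l_ts)+O(K^CR^{-1}).
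$$
Multiply this by $\mu_ae(-a(t_+-t_0))$ and sum over $|a|\le N$. By \eqref{eq_weights}, up to exponentially small errors, the only terms of the sum over $\cT$ that survive are the one with $t=t_+$ and the conjugate of the one with $t=t_-$. Since $Z(a)$ is independent of $s$, the result is
$$
\mathrm{const}+R^{-5/6}\left(z_+e(\iota s)+z_-e(-\iota s)\right)+O(K^CR^{-1}),\qquad|z_+|\ge K^{-C}.
$$
One of $|z_+\pm\overline{z_-}|$ is at least $|z_+|$. Taking the real or the imaginary part accordingly, and normalizing, we get (1).

For $y=0$, \eqref{eq_branches} gives $|\chi_{k+1}(0,s;p_*+a)|>1/R$ for all $s$ and all $|a|\le N+1$. So, for (2), it suffices to find $|a|\le N$ with $|\chi_{k+1}(y_1,s;p_*+a)|>1/R$. Replacing $0$ by $y_1$ changes $\partial_tP$ and $\tilde\chi$ negligibly. Let $t_+'$ be the solution of $\partial_tP(t,y_1)=\psi(t_0)+\iota$ near $t_+$. Average the sum in \eqref{eq_wkb} over $p'=p_*+a$ with the weights $\mu_ae(-at_+')$. This inserts the factor $\cos^{2N}\pi(t-t_+')$ into every integral. The factor is exponentially small outside a $K^{-C}$-neighborhood of $t_+'$, and in that neighborhood only the term $p=p_0+\iota$ has a stationary point. By Proposition \ref{prop_sp}(1) and (reg2), the average is at least $K^{-C}R^{-1/2}$ in modulus. The same then holds for one of the averaged sums.
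\end{proof}

\subsection{The variation of $g$}
The conditions that will be propagated by induction, for $k\ge2$, are the following. Let $\kappa=10^{-3}$.
\begin{itemize}
\item[(ind1)] $|\Phi_k'|+|\Phi_k''|>q_k^{1-\kappa}$ on $\T$.
\item[(ind2)] If $t,t'$ are critical points of $\Phi_k$, $t'\ne\pm t$, and $|\ell|\le q_k$, then
$$
\|\Phi_k(t')-\Phi_k(t)+q_k\ell\cdot\beta\|>q_k^{-5d}.
$$
\end{itemize}
Since $\|\Phi_k\|_{C^6}\lesssim q_k$, condition (ind1) implies that the distances between critical points are $\gtrsim q_k^{-\kappa}$.

\begin{lem}\label{lem_test}
Let $y_*$ be a critical point of $\Phi_{k+1}$, and let stage $k$ be regular at $y_*$. Suppose that stage $k+1$ satisfies {\rm(ind1)}, and {\rm(ind2)} with $t=y_*$. Write $q=q_{k+1}$. Then there are $\vartheta\in\R$ and a real trigonometric polynomial $\dot g$ with zero mean, whose degree and maximum modulus are at most $q^C$, with the following property. If the endpoints of an interval $I\subset\R$ are at least $q^{-2}$ away from the critical points of $\Phi_{k+1}$, then, in the $C^2$ norm in $s$,
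$$
\int_I\dot X_{k+1}(t,s)\,dt=\mathrm{const}+N_+\cos(2\pi s+\vartheta)+N_-\cos(2\pi s-\vartheta)+O\left((1+|I|)q^{-1/8}\right).
$$
Here $N_\pm=\#(I\cap(\pm y_*+\Z))$. If $y_*\in\frac12\Z$, then $\vartheta=0$ and $N_-$ is replaced by $0$.
\end{lem}
\begin{proof}
We omit the index $k+1$. Take $G_p$ from Lemma \ref{lem_caustic}(1). Let $G$ be a real trigonometric polynomial of degree at most $q$, bounded by $q^C$, with $G((p-\Phi(y_*))/q)=\pi G_p/q$. The functions
$$
Y_\ell=\frac q\pi\sum_pG(x_p-\ell\cdot\beta)|\chi_\ell(\cdot\,;p)|^2
$$
satisfy $\|Y_\ell\|_{C^4}\le q^C(1+|\ell|)^{-m}$. By Lemma \ref{lem_caustic}(1), \eqref{eq_flat}, and evenness,
\begin{equation}\label{eq_Y}
Y_0(\pm y_*,s)=\mathrm{const}+\cos(2\pi s\pm\vartheta)+O(q^{-1/8}).
\end{equation}
If $y_*\in\frac12\Z$, this function is even in $s$, and we may take $\vartheta=0$ after possibly changing the sign of $G$. Let $N=q^{11d}$, let $T>N^2$ be a large power of $q$, and put
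$$
\dot g(x)=G(x)|\Phi''(y_*)|^{1/2}\re\sum_{|a|\le N}\mu_a(T+a)^{1/2}\,e\left(-(T+a)(qx+\Phi(y_*))-\tfrac18\sgn\Phi''(y_*)\right).
$$
It has zero mean. Substitute it into \eqref{eq_var} and use $qx_p=p-X$. Up to a constant factor, the term with indices $\ell,a$ is
$$
\mu_a(T+a)^{1/2}\,Y_\ell\;e\big((T+a)(X-\Phi(y_*)+q\ell\cdot\beta)\big).
$$
By \eqref{eq_flat}, replacing $X$ by $\Phi$ in the exponent costs $O(T^3q^{C-m/2})$ in $C^2$. Proposition \ref{prop_sp}(1), applied on each period, shows that the integral over $I$ equals
$$
\re\sum_\ell\sum_{t\in I\colon\Phi'(t)=0}\varkappa_t\,Y_\ell(t,s)\,e(TD_{t,\ell})\cos^{2N}(\pi D_{t,\ell})+O\left((1+|I|)q^C(T^{-1/2}+T^3q^{-m/2})\right).
$$
Here $D_{t,\ell}=\Phi(t)-\Phi(y_*)+q\ell\cdot\beta$, $|\varkappa_t|\le q$, and $\varkappa_t=1$ for $t\equiv\pm y_*$. Fix $T=q^C$ with $C$ so large that the first error is less than $1/q$. The second one is then small by the choice of $m$, and so is the sum over $|\ell|>q$. For $|\ell|\le q$, we have $\|D_{t,\ell}\|\ge q^{-5d}$ unless $\ell=0$ and $t\equiv\pm y_*$. This follows from (ind2) and the Diophantine property of $\beta$. By \eqref{eq_weights}, only the terms \eqref{eq_Y} remain.
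\end{proof}

\section{The inductive construction: general scheme}
For $k\ge2$, let $\cG_k$ be the set of $(\ep,E,\gamma)$ for which stage $1$ is regular at $0$ and stages $2,\ldots,k$ satisfy (ind1) and (ind2). At stage $2$, we only require (ind2) with $t=0$.

On $\cG_k$, each stage $j=2,\ldots,k$ is regular at every $y$. Indeed, (reg1) follows from (ind1) and (ind2). By (ind1), there is $0<t_1\le2q_j^{-(1-\kappa)/2}$ with $\Phi_j(t_1)=\Phi_j(0)\pm1$. Then (reg2) follows, inductively, from Lemma \ref{lem_caustic}(2) for stage $j-1$. As a consequence, {\it on $\cG_k$, Lemma $\ref{lem_test}$ provides a variation of $X_k$ for $y_*=0$ and, if $k\ge3$, for every critical point $y_*$ of $\Phi_k$.}

In this section we write $q=q_k$, $q'=q_{k+1}$, and estimate probabilities in $\gamma$ with $(\ep,E)$ fixed.

\subsection{Transversality}
Let $B_L(\gamma)$ be the set of $\gamma'\in[-1,1]^\N$ that differ from $\gamma$ only in the coordinates $i\le L$, with $\sum_i|\gamma_i'-\gamma_i|\le1/L$. A real function $F$ on $B_L(\gamma)$ is {\it $L$-transversal at $\gamma$} if its second partial derivatives are bounded by $L$, and $|\partial_iF(\gamma)|\ge1/L$ for some $i\le L$.

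\begin{lem}\label{lem_trans}
Let $\cA,\cZ$ be events and $L\ge1$. Suppose that, for every $\gamma\in\cA$, the set $\cZ\cap B_L(\gamma)$ is covered by at most $M$ sets $\{|F|\le\xi\}$ with $F$ being $L$-transversal at $\gamma$. Then $\PP(\cA\cap\cZ)\lesssim ML^4\xi$.
\end{lem}
\begin{proof}
Fix the coordinates $i>L$, and divide the remaining cube into equal cubes with side between $1/(4L^3)$ and $1/(2L^3)$. Consider a small cube containing some $\gamma\in\cA$. For each of the corresponding functions $F$, one partial derivative is at least $1/(2L)$ in modulus on the whole cube. So $\{|F|\le\xi\}$ has relative measure $O(L^4\xi)$ in it.
\end{proof}

Let $\Theta=(q/\sigma)^{Cr}$ with a large $C$. By \eqref{eq_growth}, we can choose $Q$ so that
\begin{equation}\label{eq_Theta}
\Theta\le(q')^{10^{-6}}.
\end{equation}
Each variation $\dot g$ of stage $k$ has $\|\dot g\|_*\le\Theta$. It involves at most $\Theta$ first coordinates of $\gamma$, and $\sum_i|\dot\gamma_i|\le\Theta/q$. Therefore, $|\dot F|\ge D/q$ implies $|\partial_iF|\ge D/\Theta$ for some $i\le\Theta$.

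\begin{prop}\label{prop_step}
For $k\ge2$, we have $\PP(\cG_k\setminus\cG_{k+1})\lesssim1/q_k$.
\end{prop}
\begin{proof}
Let $\phi=\Phi_{k+1}/q'$ and $\xi=(q')^{-\kappa}$. The derivatives of $\phi$ in $t$ and $\gamma$ up to order six are $O(1)$. For $\gamma\in\cG_k$, take the variation with $y_*=0$, and let $I$ be a period. By \eqref{eq_next},
$$
q\dot\phi(t)=\mathrm{const}+\cos2\pi t+O(q^{-1/8})\quad\text{in }C^2.
$$
The remainder is even and periodic, so its derivative vanishes on $\frac12\Z$. Hence
\begin{equation}\label{eq_monotone}
q|\dot\phi''|\ge1\ \text{ on }\tfrac12\Z,\qquad-q\dot\phi'(t)\ge\dist(t,\tfrac12\Z)\ \text{ on }[0,\tfrac12].
\end{equation}

Consider (ind1), and let $\xi_1=\xi^{1/100}$. The functions $\phi''(0)$ and $\phi''(1/2)$ are $\Theta$-transversal. So both exceed $\xi_1$ in modulus, except with probability $O(\Theta^4\xi_1)$. In that case (ind1) holds within distance $\xi_1^2$ of $\frac12\Z$. If it fails elsewhere, then $|\phi'(t)|+|\phi''(t)|\le\xi$ for some $t\in[\xi_1^2,\frac12-\xi_1^2]$. This implies $|\phi'(t_i)|\lesssim\xi$ at a point $t_i$ of a fixed $\xi^{1/2}$-net in this interval. Each $\phi'(t_i)$ is $\Theta\xi_1^{-2}$-transversal by \eqref{eq_monotone}. So this event has probability $O(\Theta^4\xi_1^{-8}\xi^{1/2})$. Both bounds are $O(1/q)$ by \eqref{eq_Theta}.

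Now let $\gamma\in\cG_k$ satisfy (ind1) at stage $k+1$. The critical points of $\phi$ continue smoothly to $B_{q'}(\gamma)$, and no new ones appear. If (ind2) fails at a point of this set, then one of the functions
$$
F=\phi(t')-\phi(t)+\ell\cdot\beta-j/q'
$$
is at most $(q')^{-5d}$ in modulus there. Here $t\ne t'$ are critical points in $[0,\frac12]$, $|\ell|\le q'$, and $j\in\Z$; at most $(q')^d$ such functions are relevant. Since $t,t'$ are critical, $\dot F=\dot\phi(t')-\dot\phi(t)$, and $|\dot F|\gtrsim\xi^2/q$ by \eqref{eq_monotone}. The second derivatives of $F$ are $O(1/\xi)$. Thus $F$ is $q'$-transversal, and the probability is $O((q')^{4-4d})$.
\end{proof}

\subsection{Stretching of the Birkhoff sums}
Let $\delta=(q')^{-1/100}$, and define
$$
\mathbf v(t,y;\rho)=\frac1\rho\int_0^\rho\nabla X_k(t+s,y)\,ds,\qquad\cB_k=\Big\{(t,y)\in\T^2\colon\inf_{\rho>0}|\mathbf v(t,y;\rho)|\le\delta\Big\}.
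$$
One can think of $\mathbf v$ as the mean velocity of a classical particle, and of $\cB_k$ as the set of trajectories that nearly return to their starting point.

\begin{prop}\label{prop_return}
For $k\ge3$, we have $\int_{\cG_k}|\cB_k|\,d\PP\lesssim q_k^{-1/30}$.
\end{prop}
\begin{proof}
We omit the index $k$ in $X_k$ and $\Phi_k$. Fix $\gamma\in\cG_k$, and consider the points $(t,y)$ such that
\begin{itemize}
\item[(a)] $\Phi(t)$ is at least $1/q$ away from all critical values of $\Phi$;
\item[(b)] $|\sin(2\pi y\pm\vartheta)|\ge q^{-1/20}$ for the numbers $\vartheta$ associated in Lemma \ref{lem_test} to all critical points of $\Phi$.
\end{itemize}
There are $O(q^\kappa)$ critical points, and $|\Phi'|\gtrsim q^{1-2\kappa}\dist(\cdot,\{\Phi'=0\})$ by (ind1). Hence (a) and (b) exclude a set of measure $O(q^{-1/30})$.

Assume (a) and (b), and let $\rho_*=\delta^{-1/10}$. Any $t'$ with $|X(t',y)-X(t,y)|\le1/(2q)$ is at least $q^{-2}$ away from the critical points of $\Phi$, and $|\partial_tX(t',y)|\ge1/q$. Thus the equation $X(t+\rho,y)=X(t,y)$ has at most $q\rho_*$ roots $\rho_i\in(0,\rho_*+1]$. They are simple and continue smoothly to $B_L(\gamma)$, where $L=\Theta\rho_*$. Consider the following functions of $\gamma$:
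$$
F_0=\bar X'(y),\qquad F_i=\int_0^{\rho_i}\partial_yX(t+s,y)\,ds\quad(i\ge1).
$$
Suppose that $|\mathbf v(t,y;\rho)|\le2\delta$ at some point of $B_L(\gamma)$. If $\rho\ge\rho_*$, the second component of $\mathbf v$ is $F_0+O(q/\rho)$, so that $|F_0|\le q^2\delta^{1/10}$. The first component is $(X(t+\rho,y)-X(t,y))/\rho$. This rules out $\rho\le q^{-3}$. It also shows that any other $\rho\le\rho_*$ is within $O(q\delta\rho_*)$ of some $\rho_i$, in which case $|F_i|\le q^3\delta^{9/10}$.

We now check transversality. For $y_*=0$, Lemma \ref{lem_test} and (b) give $|\dot F_0|\ge q^{-1/20}$. Next, with $I=[t,t+\rho_i]$,
$$
\dot F_i=\int_I\partial_y\dot X(s,y)\,ds+\dot\rho_i\,\partial_yX(t+\rho_i,y).
$$
The last term is $O(q^{C-m/2})$ by \eqref{eq_var} and \eqref{eq_flat}. If $I$ meets $\Z$, take $y_*=0$, so that $N_+\gtrsim1+|I|$. If $I$ meets $\frac12+\Z$ but not $\Z$, take $y_*=\frac12$. Otherwise $I$ lies within a half-period. By Rolle's theorem and \eqref{eq_flat}, it then contains a critical point $y_*$ of $\Phi$, for which $N_+=1$ and $N_-=0$. In all cases, $|\dot F_i|\ge q^{-1/20}$. The second derivatives of $F_i$ are at most $q^C\rho_*$. Thus $F_0$ is $\Theta$-transversal, and the other $F_i$ are $L$-transversal.

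Now fix $(t,y)$ instead of $\gamma$. Let $\cA_{t,y}$ be the set of $\gamma\in\cG_k$ for which (a) and these transversality properties hold. Apply Lemma \ref{lem_trans}, first to $F_0$ and then to the other $F_i$:
$$
\PP\left(\cA_{t,y}\cap\{(t,y)\in\cB_k\}\right)\lesssim\Theta^4q^2\delta^{1/10}+q\rho_*L^4q^3\delta^{9/10}\lesssim1/q.
$$
We have shown that each $\gamma\in\cG_k$ belongs to $\cA_{t,y}$ for all $(t,y)$ outside a set of measure $O(q^{-1/30})$. It remains to use Fubini's theorem.
\end{proof}

\begin{prop}\label{prop_ac}
If $\sum_k|\cB_k|^{1/2}<\infty$, then the operator $U$ with frequency $(\alpha,\beta)$ has purely absolutely continuous spectrum.
\end{prop}
\begin{proof}
By \eqref{eq_sum}, it suffices to consider $\bar U$. Conjugation by $e(n\cdot\theta)$ multiplies $\bar U$ by a constant, so we only need the spectral measure $\nu$ of the vector $1$. It is the weak limit of the corresponding measures $\nu_k$ of $\bar U_k$.

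The function $\inf_\rho|\mathbf v|$ has Lipschitz constant $O(q)$. So there is a function $0\le\zeta\le1$, equal to $1$ outside $\cB_k$, with $|\nabla\zeta|\lesssim q/\delta$ and $\inf_\rho|\mathbf v|\ge\delta/2$ on its support. We view it as a function of $\theta$. The change of variables preserves the measure and distorts gradients by at most $O(q)$. For $i=k,k+1$, let $\nu_i^\zeta$ be the spectral measure of $\bar U_i$ and $\zeta$. In the total variation norm,
\begin{equation}\label{eq_cut}
\|\nu_i-\nu_i^\zeta\|\le2\|1-\zeta\|_{L^2}\le2|\cB_k|^{1/2}.
\end{equation}
The Fourier coefficients of $\nu_i^\zeta$ are
$$
M_i(j)=\int_{\T^2}\zeta(\theta+j\alpha_i)\,\zeta(\theta)\,e(S_jc_i(\theta))\,d\theta.
$$
For $j\ge1$ and $\rho=j/q'$, we have, in $C^1$,
\begin{equation}\label{eq_birkhoff}
S_jc_{k+1}=\frac j{q\rho}\int_0^\rho X_k(t+s,y)\,ds+O\left(q^C+jq^C(q')^{-1/2}\right).
\end{equation}
Indeed, by \eqref{eq_holder} we may replace $c_{k+1}$ by $c_k$, and by smoothness we may discard the frequencies $|n|>(q'/q)^{1/2}$. For the remaining ones, $\sum_{0\le l<j}e(ln\cdot\alpha_{k+1})$ is $O(q)$ if $n\notin\Gamma_k$, and equals $\int_0^je(s\,n\cdot b_k/q')\,ds+O(j|n|/q')$ if $n\in\Gamma_k$. Similarly, $S_jc_k=jX_k/q+O(q)$, which corresponds to $\rho\to0$.

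Let $j_0=(q')^{1/10}$. For $j\ge j_0$ and both values of $i$, it follows that $|\nabla S_jc_i|\gtrsim j\delta/q$ on the support of $\zeta$. The second derivatives of $S_jc_i$ are $O(j)$. One integration by parts gives
$$
|M_i(j)|\le q^C\delta^{-2}j^{-1},\qquad j\ge j_0.
$$
For $0\le j<j_0$, the Lipschitz dependence of $c$ on $\omega$ gives $|M_k(j)-M_{k+1}(j)|\le q^C\delta^{-1}j_0^2/q'$. By Parseval's identity, $\nu_k^\zeta$ and $\nu_{k+1}^\zeta$ have $L^2$ densities, at a distance at most $(q')^{-1/50}$ from each other. Together with \eqref{eq_cut}, this shows that $\sum_k\|\nu_{k+1}-\nu_k\|<\infty$. Hence $\nu$ is a total variation limit of the absolutely continuous measures $\nu_k^\zeta$.
\end{proof}

\section{The initial step and the proof of Theorem \ref{th_main}}
The induction is started from the Maryland model, for which \eqref{eq_free} is explicit.

\begin{prop}\label{prop_start}
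One can choose $q_1$, then arbitrarily large $K_1$ and $q_2$, so that $\PP(\cG_2)>1-\eta/2$ for all sufficiently small $\sigma$.
\end{prop}
\begin{proof}
For fixed $q_1,K_1,q_2$, the conditions that define $\cG_2$ are open in $g$. So it suffices to verify them for $g=0$ on a subset of $\Pi$ of relative measure greater than $1-\eta/2$.

{\it Stage $1$.} Here $\alpha_1=(1/q_1,0)$ and $(t,y)=(\theta_2,q_1\theta_1)$. The variable $t$ is not shifted, and all objects depend on $t$ and $E$ only through $E_t=E-2\ep\cos2\pi t$. In particular, $\Phi_1(t)=\Xi(E_t)$, where $\Xi$ is analytic, bounded, and strictly decreasing on $\R$. On the relevant compact range, $\Xi'\le-c(\Pi)q_1$ with $c(\Pi)>0$. Therefore, $\Phi_1$ has exactly two critical points $0$ and $1/2$, both non-degenerate. Fix $q_1\ge3$ so large that $\Phi_1(0)-\Phi_1(1/2)>1$ on $\Pi$. This difference is analytic in $E$ and tends to $0$ as $E\to\infty$, so it is non-integer almost everywhere. There is a unique $t_1\in(0,1/2)$ with $\Phi_1(t_1)=\Phi_1(0)-1$, and $E_{t_1}=\Xi^{-1}(\Xi(E-2\ep)-1)$ is strictly increasing in $E$.

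Write $\chi_1(t,0;p)=\chi(E_t;p)$. For fixed $\ep$, the function $\chi(E';p)$ is real analytic in $E'\in\R$. As $E'\to+\infty$, the function $c$ is constant in $(\theta_1,\theta'')$ up to $O(E'^{-2})$, with all derivatives. Hence $h,h_1=O(E'^{-2})$, and \eqref{eq_free} gives
$$
(1+\ii E')A_{1,0}\,e(h_1)=1+2\ep\cos(2\pi\theta_1)/E'+O(E'^{-2}).
$$
So neither $\chi(\cdot\,;0)$ nor $\chi(\cdot\,;-1)$ vanishes identically, and their zeros are discrete. Thus, for almost every $(\ep,E)$, (reg1) and (reg2) hold at $y=0$ with $p_0=0$, $\iota=-1$, and some $K$. For large $K_1$, they hold with $K=K_1$ outside a set of relative measure $\eta/8$.

{\it Stage $2$.} For $g=0$, the function $c$ does not depend on the frequency. As in \eqref{eq_flat}, $\Phi_2=q_2\phi+O(q_2^{-m/2})$ in $C^6$, where $\phi(y)$ is the average of $c$ over $\{\theta\in\T^d\colon q_1\theta_1=y\}$ and does not depend on $q_2$. We use $z=(E+\ii)/\ep\in\C_+$ as a coordinate on $\Pi$. Then
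$$
\phi(y)=\pi^{-1}\im\Lambda(u,z)-1/2,\qquad u=\cos2\pi y,
$$
where $\Lambda$ is the same average of $\log(z-V/\ep)$. It is holomorphic in $z$. Being even and analytic in $y$, it is analytic in $u\in[-1,1]$. Let
$$
F_1=\partial_u\Lambda,\qquad F_2=\frac{\Lambda(u,z)-\Lambda(1,z)}{u-1}.
$$
Expanding the logarithm, we see that both functions equal $-2q_1^{-1}z^{-q_1}+O(|z|^{-q_1-1})$ for large $z$. So, for every $u$, the zeros of $\partial_zF_1\cdot\partial_zF_2$ are discrete. The zero set of this function in $[-1,1]\times\C_+$ is therefore semi-analytic of dimension at most one, and its projection to $\C_+$ is closed and has measure zero. We remove this projection.

On the rest, $\im F_1$ has non-zero gradient in $z$. By Sard's theorem in its parametric form, for almost every $z$ the function $\im F_1(\cdot,z)$ has only simple zeros, and none at $u=\pm1$. This means that all critical points of $\phi$ are non-degenerate. The set $\mathcal O$ of such $z$ is open and has full measure. On $\mathcal O$, each critical point $t'\ne0$ is locally a smooth function of $z$, and $D(z)=\phi(t')-\phi(0)$ has the non-zero gradient $\pi^{-1}(u-1)\nabla_z\im F_2$.

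Take a compact subset of $\mathcal O\cap\Pi$ of relative measure greater than $1-\eta/8$. On this subset, (ind1) holds for all large $q_2$. For each $\ell$, the inequality $\|q_2D+q_2\ell\cdot\beta\|\le2q_2^{-5d}$ holds on a set of measure at most $C'q_2^{-5d}$, where $C'$ is independent of $q_2$ and $\ell$. Summing over $|\ell|\le q_2$, we obtain (ind2) with $t=0$ outside a set whose measure tends to zero as $q_2\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{th_main}$]
Choose $q_1,K_1,q_2,\sigma$ by Proposition \ref{prop_start}, and any $\lambda_2,\lambda_3,\ldots$ satisfying \eqref{eq_growth}. By Lemma \ref{lem_arith}, this gives uncountably many Diophantine vectors with exponent $8Q^2$. By Proposition \ref{prop_step}, the set $\cG_\infty=\bigcap_k\cG_k$ has probability at least $1-\eta/2-O(1/q_2)>1-\eta$. By Proposition \ref{prop_return},
$$
\int_{\cG_\infty}\sum_{k\ge3}|\cB_k|^{1/2}\,d\PP\lesssim\sum_{k\ge3}q_k^{-1/60}<\infty.
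$$
Let $\cG$ be the full measure subset of $\cG_\infty$ on which the series converges and $E\in(E_1,E_2)$. The conclusion follows from Propositions \ref{prop_ac} and \ref{prop_transfer}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor_main}$]
Increase $r$ if necessary, and apply Theorem \ref{th_main} with $\eta^2$ in place of $\eta$ and with small $\sigma$. Choose $\gamma$ for which the section of $\cG$ has relative measure greater than $1-\eta^2$ in $\Pi$. Then (2) follows from Chebyshev's inequality, and (1) is the result of \cite{KPS2} quoted in the introduction.
\end{proof}

\end{document}
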